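\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\CONGEST}{$\mathsf{CONGEST}$\xspace}
\newcommand{\LOCAL}{$\mathsf{LOCAL}$\xspace}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Adv}{\textsc{Advance}}

\begin{document}
\title{Deterministic Distributed Vertex Coloring\\ in $\tO(\log^{3/2} n)$ Rounds, via Pipelined Rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}
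\maketitle

\begin{abstract}
We give a deterministic distributed algorithm that computes a $(\Delta+1)$-vertex coloring in $\tO(\log^{3/2} n)$ rounds of the \LOCAL model. This improves the $O(\log^2\Delta\cdot\log n)$ bound of Ghaffari and Kuhn [FOCS'21] and the $\tO(\log^{5/3} n)$ bound of Ghaffari and Grunau [FOCS'24]. More precisely, up to $\poly(\log\log n)$ factors, the round complexity is $\log n\cdot\min\{\log\Delta,\ \log n/\log\Delta\}$.

For small degrees, we speed up the rounding of Ghaffari and Kuhn by letting the nodes fix the bits of their colors at different speeds. For large degrees, we derandomize a fast randomized coloring algorithm as a black box, using a clustering in which each neighborhood meets few clusters.

We also obtain faster algorithms for $(\mathit{degree}+1)$-list coloring with polynomially many colors: $\tO(\log^{3/2}\Delta)\cdot\log n$ rounds with $O(\log n)$-bit messages, and $\tO(\log^{8/5} n)$ rounds with unbounded messages. The latter lowers the randomized complexity of $(\Delta+1)$-coloring to $\tO(\log^{8/5}\log n)$.
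\end{abstract}

\setcounter{page}{0}
\thispagestyle{empty}
\newpage
\tableofcontents
\setcounter{page}{0}
\thispagestyle{empty}
\newpage

\section{Introduction}
Repeated random color trials give a $(\Delta+1)$-coloring of an $n$-node network in $O(\log n)$ rounds. How close a deterministic algorithm can come to this bound is a basic question about distributed graph algorithms; see~\cite{BE13} for its history. This paper narrows the gap. We begin with the model and the known bounds, and then turn to our results.

\subsection{Background on the Coloring Problem}
\paragraph{Model.} The network is a graph $G=(V,E)$ with at most $n$ nodes and maximum degree at most $\Delta$. Every node knows $n$, $\Delta$, and its own unique $O(\log n)$-bit identifier. Time proceeds in synchronous rounds, in which the nodes exchange messages with their neighbors and compute without restriction. Messages are unbounded in the \LOCAL model~\cite{Lin92} and have $O(\log n)$ bits in the \CONGEST model. In the \emph{$(\mathit{degree}+1)$-list coloring} problem, each node $v$ has a list $L_v\subseteq\{1,\dots,C\}$ with more colors than it has neighbors, and we want a proper coloring from these lists. Giving every node the list $\{1,\dots,\Delta+1\}$ yields the $(\Delta+1)$-coloring problem.

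\paragraph{State of the Art.} The randomized $O(\log n)$ bound goes back to~\cite{Lub86,ABI86}. The first deterministic $\poly(\log n)$-round algorithm came from the network decomposition of Rozho\v{n} and Ghaffari~\cite{RG20}. Ghaffari and Kuhn~\cite{GK21} then found a direct algorithm, based on rounding fractional color assignments, that takes $O(\log^2\Delta\cdot\log n)$ rounds. It works in \CONGEST, where its bound for lists is $O(\log^2 C\cdot\log n)$. In \LOCAL, Ghaffari and Grunau combined local rounding with clustering and reached first $\tO(\log^2 n)$~\cite{GG23} and then $\tO(\log^{5/3}n)$~\cite{GG24} rounds, even for maximal independent set. Together with the algorithm of Chang, Li, and Pettie~\cite{CLP20}, this gives a randomized bound of $\tO(\log^{5/3}\log n)$. The bounds of~\cite{GG24} in \LOCAL and of~\cite{GK21} in \CONGEST have remained the best polylogarithmic ones; see the recent overview in~\cite{FK26}.

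\subsection{Our Contribution}
Our main result is the following.

\begin{theorem}\label{thm:main}
There is a deterministic \LOCAL algorithm that computes a $(\Delta+1)$-coloring in
\[
O\big(\log\Delta\cdot\log n\cdot(\log\log\Delta)^3\big)\ \text{ rounds if } \Delta\le 2^{\sqrt{\log n}},
\qquad
O\Big(\frac{\log^2 n\cdot(\log^* n)^2}{\log\Delta}\Big)\ \text{ rounds otherwise.}
\]
In particular, it takes $\tO(\log^{3/2}n)$ rounds on all graphs.
\end{theorem}

For every $\Delta$, this saves a factor of $\log\Delta$ over~\cite{GK21}, up to a $(\log\log\Delta)^3$ factor. Beyond $\Delta=2^{\sqrt{\log n}}$, the bound \emph{decreases} with the degree, and for $\Delta\ge n^{\Omega(1)}$ it is $O(\log n\,(\log^* n)^2)$. Applied to the line graph, the theorem also gives a $(2\Delta-1)$-edge coloring in $\tO(\log^{3/2}n)$ rounds.

Our rounding method works with small messages and with lists.

\begin{theorem}\label{thm:congest}
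For $C\le\poly(n)$, the $(\mathit{degree}+1)$-list coloring problem can be solved deterministically in the \CONGEST model within each of the following numbers of rounds:
\begin{enumerate}
\item[(a)] $O\big(\log\Delta\cdot(\log\log\Delta)^3\cdot(\log n+\log\Delta\cdot\log C)\big)$,
\item[(b)] $O\big(\log^{3/2}\Delta\cdot(\log\log\Delta)^2\cdot\log n\big)$.
\end{enumerate}
\end{theorem}

Part (a) contains the first case of Theorem~\ref{thm:main}. Part (b) improves the \CONGEST bound of~\cite{GK21} over the whole range of $\Delta$. As a function of $n$ alone, it lowers $O(\log^3 n)$ to $\tO(\log^{5/2}n)$.

\paragraph{Other implications, list coloring and randomized coloring.} In \LOCAL, we also get below the exponent $5/3$ for lists, and hence for randomized algorithms.

\begin{corollary}\label{crl:list}
For $C\le\poly(n)$, there is a deterministic \LOCAL algorithm for $(\mathit{degree}+1)$-list coloring that takes $\tO(\log^{8/5}n)$ rounds.
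\end{corollary}

\begin{corollary}\label{crl:rand}
There is a randomized \LOCAL algorithm that, with high probability, computes a $(\Delta+1)$-coloring in $\tO(\log^{8/5}\log n)$ rounds.
\end{corollary}

\paragraph{What remains open.} The natural goal is a deterministic bound of $\tO(\log n)$ for all $\Delta$. We do not reach it. Theorem~\ref{thm:main} attains this bound only when $\log\Delta$ or $\log n/\log\Delta$ is at most $\poly(\log\log n)$, and it is furthest from it near $\Delta=2^{\sqrt{\log n}}$. We also do not obtain the exponent $3/2$ for general lists. Finally, unlike the algorithm of~\cite{GK21}, ours use combinatorial objects that the nodes find by exhaustive local search.

\subsection{Our Method in a Nutshell}
\paragraph{Pipelined rounding.} Think of colors as strings of $h=O(\log\Delta)$ bits. The nodes fix their bits one after another, and they try to keep the conditional expectation of the number of conflicts from growing. If all nodes fix one bit, a loss factor of $1+\eps$ costs $O(1/\eps)$ rounds. Over $h$ bits one needs $\eps\approx 1/h$, which explains the factor $\log^2\Delta$ in~\cite{GK21}.

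Suppose, however, that $v$ has fixed more bits than its neighbor $u$. Then their conflict probability does not depend on the next bit of $v$, and the two nodes can move simultaneously without any loss. Only \emph{tied} edges, whose endpoints have fixed equally many bits, cause a loss. We therefore let the nodes advance at different speeds. A random starting delay is not enough: two nodes with the same delay stay tied throughout, and their loss is exponential in $\eps h$. Instead, we perturb the speed of each node at every dyadic time scale. Whatever happened before, an edge then has only $O(\log^2 h)$ expected ties in each dyadic time interval, and $\eps\approx 1/\log^3 h$ suffices. The perturbations have few bits, so they can be chosen by ordinary rounding.

\paragraph{Lists.} This argument assumes that every node would complete its string uniformly at random, which is inappropriate once the lists have become sparse. We have two remedies. The first hashes the colors so that the lists look dense, and it lets a node wait while the current hash function is bad for its list. This gives Theorem~\ref{thm:congest}(a). The second lets each node follow the distribution of its own list. Now edges that are not tied also cause a loss, but a square-root potential reduces it from $\eps$ to $\eps^2$ per step. Thus $\eps\approx h^{-1/2}$ suffices, which gives Theorem~\ref{thm:congest}(b).

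\paragraph{Large degrees.} When $\Delta$ is large, coloring has an $O(\log^* n)$-round randomized algorithm with error probability $\exp(-\Delta^{\Omega(1)})$~\cite{HKNT22}. We group the nodes into clusters so that the view of each node meets at most $g$ clusters, where $g$ is a small power of $\Delta$. The error probability is then below $n^{-cg}$ for a large constant $c$. We show that, in this situation, all clusters can select good random strings simultaneously, with one exchange of information. The running time is dominated by computing the clusters, which is faster when $g$ is larger.

\subsection{Other Related Work}\label{subsec:related}
\paragraph{Dependence on the degree.} With only an additive $O(\log^* n)$ dependence on $n$, the best known bound is $O(\sqrt{\Delta}+\log^* n)$, due to Fuchs and Kuhn~\cite{FK26}. It is smaller than our bounds when $\Delta=O(\log^2 n)$. The only known lower bound for $(\Delta+1)$-coloring is $\Omega(\log^* n)$~\cite{Lin92}.

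\paragraph{Rounding and hashing.} Choosing a color by repeatedly splitting the color space is an idea of~\cite{Kuh20,BKM20}. Our basic rounding step (Lemma~\ref{lem:round}) is that of~\cite{GK21}, in the form with signed costs due to Faour et al.~\cite{FGGKR23}. Node weights that steer the rounding also appear in~\cite{GK21}. Random delays at several time scales are familiar from the packet routing schedules of Leighton, Maggs, and Rao~\cite{LMR94}. Fuchs and Kuhn~\cite{FK26} use a common sequence of hash functions, one of which maps any given list to many values. Lemma~\ref{lem:hash} is a variant of this for most functions in the sequence and for shrinking lists.

\paragraph{Clustering and derandomization.} Using clusterings in which each node sees few clusters as a tool for derandomization is an idea of Ghaffari and Grunau~\cite{GG23,GG24}. They obtain such clusterings by derandomizing the head starts of Miller, Peng, and Xu~\cite{MPX13}. The algorithm of~\cite{GG23} achieves radius $O(D)$ in $\tO(D^2\log n)$ rounds, and~\cite{GG24} develops a faster sampling procedure for the head starts. We give a short self-contained construction that takes $O(D\log n\log^* n)$ rounds and whose guarantee holds at every node. Its weights play the role of head starts. Overstating $n$ to a randomized algorithm, and fixing random strings by a union bound over all instances, are known devices~\cite{CKP19,GK19}. Lemma~\ref{lem:derand} uses the clustering to apply them at a much larger error probability.

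\subsection{Mathematical Preliminaries and Outline}
Logarithms are binary, $[a]=\{1,\dots,a\}$, and $\tO(f)$ stands for $O(f\cdot\poly(\log f))$. The graph $G^r$ joins all pairs of nodes at distance at most $r$ in $G$. We assume that $4\le\Delta<n$ and $C\le\poly(n)$, and we truncate all lists to at most $\Delta+1$ colors. Our proofs for the \LOCAL model remain valid for identifiers of $\poly(n)$ bits, which we use for Corollary~\ref{crl:rand}.

Section~\ref{sec:basic} recalls local rounding, and Section~\ref{sec:pipe} develops its pipelined version. Section~\ref{sec:coloring} proves Theorem~\ref{thm:congest}. Section~\ref{sec:high} treats large degrees and proves Theorem~\ref{thm:main} and the two corollaries. The clustering algorithm is in Section~\ref{sec:cluster}.

\section{Basic Local Rounding}\label{sec:basic}
We use the following result on weighted average defective coloring.

\begin{lemma}[{\cite[Lemma 2.3]{GK21}}]\label{lem:defective}
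Consider a properly $q$-colored graph in which every edge has a non-negative weight known to its endpoints. For every integer $K\ge1$, one can deterministically compute a $K$-coloring whose monochromatic edges carry at most a $2/K$ fraction of the total weight. This takes $O(K+\log^* q)$ rounds with $O(\log q)$-bit messages.
\end{lemma}

The next lemma is essentially from~\cite{GK21,FGGKR23}. We include a proof of the exact form that we need.

\begin{lemma}[Rounding Lemma]\label{lem:round}
Consider a properly $q$-colored graph, an integer $\kappa\ge1$, and $\eta\in(0,1]$. Each node $v$ has to choose a string $z_v\in\{0,1\}^\kappa$. Let
\[
F(z)=\sum_v f_v(z_v)+\sum_{e=\{u,v\}}f_e(z_u,z_v),
\]
where the real-valued \emph{node term} $f_v$ is known to $v$ and the real-valued \emph{edge term} $f_e$ is known to both endpoints of $e$. In $O(\kappa^2/\eta+\kappa\log^* q)$ rounds with $O(\log q)$-bit messages, one can deterministically compute $z$ with
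\[
F(z)\le \E[F]+\eta\sum_e\E|f_e|,
\]
where the expectations are over independent uniform strings.
\end{lemma}
\begin{proof}
First let $\kappa=1$. Give each edge the weight $w_e=\E|f_e|$. Since $|f_e|\le4w_e$ everywhere, we always have $f_e-\E[f_e]\le5w_e$. Apply Lemma~\ref{lem:defective} with $K=\lceil10/\eta\rceil$, and let $F'$ be $F$ without the terms of the monochromatic edges. Process the $K$ classes in turn. Each node of the current class picks a bit that does not increase the conditional expectation of $F'$. They can do so simultaneously, since no term of $F'$ involves two of them. In the end, $F'(z)\le\E[F']$. The omitted terms exceed their expectation by at most $5\cdot(2/K)\sum_e w_e\le\eta\sum_e w_e$.

For general $\kappa$, we fix one bit of all strings at a time. Let $A=\sum_e|f_e|$, let $\E_j$ denote the expectation given the first $j$ bits of all strings, and let $\Pi_j=\E_j[F+\eta(1-j/\kappa)A]$. As a function of the bits in position $j+1$, the quantity $\Pi_{j+1}$ is a sum of node and edge terms, and the term of $e$ has absolute value at most $2\,\E_{j+1}|f_e|$. The case $\kappa=1$ with precision $\eta/(2\kappa)$ thus gives
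\[
\Pi_{j+1}\le\E_j[\Pi_{j+1}]+\frac{\eta}{\kappa}\,\E_j[A]=\Pi_j .
\]
Hence $F(z)=\Pi_\kappa\le\Pi_0$, as claimed.
\end{proof}

\section{Pipelined Rounding}\label{sec:pipe}
In this section, the graph has maximum degree at most $\Delta$ and comes with a proper $O(\Delta^2)$-coloring. All messages have $O(\log n)$ bits. Let $h$ be the smallest power of two with $h\ge4\log(\Delta+1)$, and set
\[
k=\log(2h),\qquad \eps=\frac{1}{48k^3}.
\]
In all applications of Lemma~\ref{lem:round} in this section, we have $\log^* q=O(k)$.

\subsection{Problem Statement}
\begin{definition}[States and Potentials]
A \emph{state} $x$ gives each node $v$ a binary string $x_v$ of length $|x_v|\le h$. In the \emph{initial state} $x^0$, all strings are empty. An edge $\{u,v\}$ is \emph{tied} if $|x_u|=|x_v|$. Each edge $e=\{u,v\}$ has a potential $\phi_e(x)\ge0$ that depends only on $x_u$ and $x_v$, and that its endpoints can evaluate in $O(1)$ rounds. Each node $v$ has a potential $\psi_v(x)\in\R$ that depends only on $x_v$. For \emph{multipliers} $\lambda_e\ge0$, we write
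\[
\Phi_\lambda(x)=\sum_e\lambda_e\,\phi_e(x)+\sum_v\psi_v(x).
\]
\end{definition}

\begin{definition}[Step Procedure]\label{def:step}
A \emph{step procedure with drift $\mu\ge0$} is given a state $x$, a set $S$ of nodes whose strings are shorter than $h$, and multipliers $\lambda_e$ known to the endpoints of $e$. It appends one bit to the string of each node in $S$, so that the new state $x'$ satisfies $\Phi_\lambda(x')\le\Phi_{\lambda'}(x)$, where
\[
\lambda'_e=\lambda_e\cdot(1+\mu)\cdot\big(1+\eps\cdot\1[e\text{ is tied in }x]\big).
\]
The potentials and the procedure only need to be defined on states that the procedure can reach from $x^0$.
\end{definition}

If all nodes moved in lockstep, the ties would cost a factor $(1+\eps)^h$. The main result of this section reduces this factor to $2$.

\begin{theorem}[Pipelining]\label{thm:pipe}
Given a $\tau$-round step procedure with drift $\mu$, one can deterministically compute, in $O(h(\tau+k))$ rounds, a state $x$ in which all strings have length $h$ and
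\[
\sum_e\phi_e(x)+\sum_v\psi_v(x)\ \le\ 2(1+\mu)^{2h}\sum_e\phi_e(x^0)+\sum_v\psi_v(x^0).
\]
\end{theorem}

\subsection{The Schedule}
Time runs from $0$ to $2h=2^k$. A \emph{dyadic interval of height} $j\in\{0,\dots,k\}$ is an interval $I=[a,a+2^j]\subseteq[0,2h]$, where $a$ is a multiple of $2^j$. Its \emph{tent function} is
\[
\Lambda_I(t)=\max\big\{0,\ \min\{t-a,\ a+2^j-t\}\big\}.
\]
For every dyadic interval $I$ of height $j\ge1$, each node $v$ will choose a number
\[
\theta_{v,I}\in\Big\{\frac{i}{2k\cdot2^j}\ :\ i=0,\dots,2^j-1\Big\},
\]
which amounts to choosing $j$ bits. At an integer time $t$, the string of $v$ will have length
\[
D_v(t)=\lfloor y_v(t)\rfloor,\qquad\text{where}\qquad y_v(t)=\frac t2+\sum_I\theta_{v,I}\,\Lambda_I(t).
\]
Between $t$ and $t+1$, exactly $k$ of the tents in this sum change, each by $\pm1$. Since $0\le\theta_{v,I}<1/(2k)$, we have $0<y_v(t+1)-y_v(t)<1$. So $D_v$ increases by $0$ or $1$ in each step, from $D_v(0)=0$ to $D_v(2h)=h$.

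Let $I=[a,a+2^j]$ be a dyadic interval, and suppose that the numbers $\theta_{v,J}$ have been fixed for all $J\supsetneq I$. For an edge $e=\{u,v\}$, define
\[
N_I(e)=\E\,\big|\{t\in\{a,\dots,a+2^j-1\}\ :\ D_u(t)=D_v(t)\}\big|,
\]
where the $\theta_{u,J}$ and $\theta_{v,J}$ with $J\subseteq I$ are independent and uniform. This is well defined, because the tents of all remaining intervals vanish on $I$. If $j=0$, then $N_I(e)$ indicates whether $e$ is tied at time $a$. If $j\ge1$ and $I',I''$ are the left and right halves of $I$, then
\begin{equation}\label{eq:tower}
N_I(e)=\E\big[N_{I'}(e)+N_{I''}(e)\big],
\end{equation}
where the expectation is over $\theta_{u,I}$ and $\theta_{v,I}$.

\begin{lemma}[Few Ties]\label{lem:ties}
For every $I$ and $e$, and for all values of the numbers $\theta_{v,J}$ with $J\supsetneq I$, we have $N_I(e)\le6k^2$.
\end{lemma}
\begin{proof}
The time $t=a$ contributes at most $1$. For an integer $t$ in the interior of $I$, condition on everything except $\theta_{v,I}$. Then $D_u(t)$ is fixed, and $y_v(t)$ is uniform on an arithmetic progression with $2^j$ terms and difference $\Lambda_I(t)/(2k2^j)$. At most $2k2^j/\Lambda_I(t)+1$ of these terms have integer part $D_u(t)$. A tie at time $t$ therefore has probability at most $2k/\Lambda_I(t)+2^{-j}$. The tent takes each of the values $1,\dots,2^{j-1}$ at most twice, so
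\[
N_I(e)\le1+4k\sum_{i=1}^{2^{j-1}}\frac1i+1\le4kj+2\le6k^2.\qedhere
\]
\end{proof}

\subsection{The Algorithm}
\begin{proof}[Proof of Theorem~\ref{thm:pipe}]
Let $c_j=(1+1/k)^{2j}$, so that $c_j<8$ for $j\le k$. By Lemma~\ref{lem:ties} and the choice of $\eps$,
\begin{equation}\label{eq:small}
\eps\,c_j\,N_I(e)\le1/k
\end{equation}
for all $j\le k$, $I$, and $e$. For an interval $I$ of height $j$, define
\[
F_I(e)=(1+\mu)^{2^j}\big(1+\eps\,c_j\,N_I(e)\big).
\]
We describe a recursive procedure $\Adv(I,\lambda)$ for $I=[a,a+2^j]$. When it is called, the numbers $\theta_{v,J}$ with $J\supsetneq I$ are fixed and known to the neighbors of $v$. In particular, the endpoints of $e$ know $F_I(e)$. The procedure turns a state $x$ with $|x_v|=D_v(a)$ into a state $x'$ with $|x'_v|=D_v(a+2^j)$ such that
\begin{equation}\label{eq:advance}
\Phi_\lambda(x')\le\Phi_{\lambda F_I}(x).
\end{equation}
Here, products of multipliers are taken edge by edge.

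\paragraph{Height zero.} Call the step procedure with multipliers $\lambda$ and $S=\{v:D_v(a+1)>D_v(a)\}$. Then \eqref{eq:advance} is exactly the guarantee of Definition~\ref{def:step}.

\paragraph{Positive height.} Let $I',I''$ be the left and right halves of $I$. We first choose the numbers $\theta_{v,I}$ by Lemma~\ref{lem:round}, with $\kappa=j$, $\eta=1/k$, and the non-negative edge terms $\lambda_e\phi_e(x)\big(N_{I'}(e)+N_{I''}(e)\big)$. By \eqref{eq:tower}, the chosen numbers satisfy
\begin{equation}\label{eq:theta}
\sum_e\lambda_e\phi_e(x)\big(N_{I'}(e)+N_{I''}(e)\big)\le\Big(1+\frac1k\Big)\sum_e\lambda_e\phi_e(x)N_I(e).
\end{equation}
Both $F_{I'}$ and $F_{I''}$ are now determined. We call $\Adv(I',\lambda F_{I''})$ and then $\Adv(I'',\lambda)$. By induction, the resulting state satisfies $\Phi_\lambda(x')\le\Phi_{\lambda F_{I'}F_{I''}}(x)$. Expanding the product and bounding the cross term by \eqref{eq:small} gives
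\[
F_{I'}(e)F_{I''}(e)\le(1+\mu)^{2^j}\Big(1+\eps\,c_{j-1}\Big(1+\frac1k\Big)\big(N_{I'}(e)+N_{I''}(e)\big)\Big).
\]
Multiply by $\lambda_e\phi_e(x)$, sum over $e$, and apply \eqref{eq:theta}. As $c_j=c_{j-1}(1+1/k)^2$, this proves \eqref{eq:advance}.

\paragraph{Wrap Up.} We run $\Adv([0,2h],\lambda)$ from $x^0$ with all multipliers equal to $1$. By \eqref{eq:small}, we have $F_{[0,2h]}(e)\le2(1+\mu)^{2h}$, which gives the claimed inequality. There are $2h$ calls of the step procedure. Choosing the numbers $\theta_{v,I}$ takes $\sum_{j=1}^k2^{k-j}\cdot O(j^2k)=O(hk)$ rounds in total.
\end{proof}

\subsection{Two Step Procedures}
Our first application concerns costs that depend on common prefixes. We write $x_u\equiv_s x_v$ if the two strings agree in their first $s$ bits.

\begin{corollary}[Prefix Rounding]\label{crl:prefix}
Suppose that each node $v$ has a cost function $f_v:\{0,1\}^h\to\R$. Suppose also that each edge $e=\{u,v\}$ has a cost $f_e(x_u,x_v)$, known to its endpoints, that is a non-negative linear combination of the indicators $\1[x_u\equiv_s x_v]$ for $0\le s\le h$. In $O(h\log^3h)$ rounds, one can deterministically find strings $x_v\in\{0,1\}^h$ whose total cost is at most $\sum_v\E[f_v]+2\sum_e\E[f_e]$, where the expectations are over independent uniform strings.
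\end{corollary}
\begin{proof}
Let $\psi_v(x)$ and $\phi_e(x)$ be the expectations of $f_v$ and $f_e$ when all strings are completed uniformly at random. If $|x_u|=a\le|x_v|$, the indicator $\1[x_u\equiv_s x_v]$ has conditional expectation
\[
2^{-\max\{s-a,0\}}\cdot\1[x_u\equiv_{\min\{a,s\}}x_v].
\]
This depends only on the first $a$ bits of $x_v$.

Now consider a step from $x$ to $x'$. If $|x_u|<|x_v|$, then $|x'_u|\le|x_v|$, and so $\phi_e(x')$ does not depend on the new bit of $v$. We can therefore include $\lambda_e\phi_e(x')$ in the node term of $u$. Only the tied edges remain as edge terms, and these terms are non-negative. Uniform new bits preserve every potential in expectation. Lemma~\ref{lem:round} with $\kappa=1$ and $\eta=\eps$ is thus a step procedure with drift $0$ and $\tau=O(k^3)$. Apply Theorem~\ref{thm:pipe}.
\end{proof}

In the second application, each node has to stay within its own set of strings.

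\begin{corollary}[List Rounding]\label{crl:listround}
Suppose that each node $v$ has a non-empty set $Q_v\subseteq\{0,1\}^h$, and that each edge $e$ has a weight $a_e\ge0$ known to its endpoints. In $O(h^{3/2}\log^2h)$ rounds, one can deterministically find strings $x_v\in Q_v$ with
\[
\sum_{e=\{u,v\}}a_e\cdot\1[x_u=x_v]\ \le\ 4\sum_{e=\{u,v\}}\frac{a_e}{\sqrt{|Q_u|\,|Q_v|}}.
\]
\end{corollary}
\begin{proof}
For a string $\sigma$, let $m_v(\sigma)$ be the number of elements of $Q_v$ that have prefix $\sigma$. We maintain $m_v(x_v)>0$. Set $\psi_v=0$. For $e=\{u,v\}$ with $|x_u|\le|x_v|$, define
\[
\phi_e(x)=\frac{a_e}{m_u(x_u)}\sqrt{\frac{m_u(x_v)}{m_v(x_v)}}\quad\text{if $x_u$ is a prefix of $x_v$,}
\]
and $\phi_e(x)=0$ otherwise. For $x_u=x_v$, this equals $a_e/\sqrt{m_u(x_u)m_v(x_v)}$, so the definition is symmetric on tied edges. Initially, $\phi_e=a_e/\sqrt{|Q_u||Q_v|}$. When all strings have length $h$, we have $x_v\in Q_v$ and $\phi_e=a_e\1[x_u=x_v]$. Let $\delta=1/(8h)$. We give a step procedure with $1+\mu=(1+\delta)^2$. Since $2(1+\delta)^{4h}<4$, Theorem~\ref{thm:pipe} then yields the claimed inequality.

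\paragraph{The random step.} Let $p_v(b)=m_v(x_vb)/m_v(x_v)$ for $b\in\{0,1\}$. Round the smaller of these two probabilities down to a multiple of $\delta/2$, and increase the other accordingly. The resulting distribution satisfies $\tilde p_v(b)\le(1+\delta)p_v(b)$, and it can be sampled from $\kappa=\log(16h)$ uniform bits. Each $v\in S$ appends a bit $b_v$ drawn from $\tilde p_v$, which preserves $m_v(x_v)>0$. We fix these bits by Lemma~\ref{lem:round} with $\eta=\min\{\eps,\sqrt\delta\}$. Below, we split each $\lambda_e\phi_e(x')$ into node and edge terms, and we bound its contribution to $\E[F]+\eta\sum_e\E|f_e|$. If $\phi_e(x)=0$, then $\phi_e(x')=0$, so assume $\phi_e(x)>0$.

\paragraph{Tied edges.} Here $x_u=x_v$, and we take $\lambda_e\phi_e(x')$ as an edge term. The ratio $\phi_e(x')/\phi_e(x)$ equals $\1[b_u=b_v]/\sqrt{p_u(b_v)p_v(b_v)}$ if both endpoints move, and $\sqrt{p_u(b_v)/p_v(b_v)}$ if only $v$ moves. In both cases, its expectation is at most $(1+\delta)^2\sum_b\sqrt{p_u(b)p_v(b)}\le(1+\delta)^2$. If neither moves, the ratio is $1$. The contribution of $e$ is thus at most $(1+\delta)^2(1+\eps)\lambda_e\phi_e(x)$.

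\paragraph{Other edges.} Let $x_u$ be a proper prefix of $x_v$, and let $r(b)=m_u(x_vb)/m_u(x_v)$. Then $\phi_e(x')=\phi_e(x)XY$, where
\[
X=\frac{\1[x_ub_u\text{ is a prefix of }x_v]}{p_u(b_u)},\qquad Y=\sqrt{\frac{r(b_v)}{p_v(b_v)}},
\]
with $X=1$ if $u\notin S$ and $Y=1$ if $v\notin S$. These variables are independent, and they satisfy $\E[X]\le1+\delta$ and $\E[Y^2]\le1+\delta$. We include $\lambda_e\phi_e(x)X$ in the node term of $u$, and we take $\lambda_e\phi_e(x)X(Y-1)$ as the edge term. Since $\eta|Y-1|\le\frac12(Y-1)^2+\frac12\eta^2$, we have
\[
Y+\eta|Y-1|\le\frac{1+Y^2+\eta^2}{2}.
\]
The contribution of $e$ is therefore
\[
\lambda_e\phi_e(x)\cdot\E[X]\cdot\E\big[Y+\eta|Y-1|\big]\le(1+\delta)^2\lambda_e\phi_e(x).
\]

This is the guarantee of Definition~\ref{def:step}. To know all these terms, the endpoints of an edge exchange their strings and $O(1)$ values of $m_u$ and $m_v$, each of $O(h)$ bits. A step takes $\tau=O(\kappa^2/\eta+\kappa k)=O(\sqrt h\log^2h)$ rounds.
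\end{proof}

\section{Coloring Algorithms}\label{sec:coloring}
We now prove Theorem~\ref{thm:congest}. The value of $h$ is as in Section~\ref{sec:pipe}, and we start by computing a proper $O(\Delta^2)$-coloring in $O(\log^* n)$ rounds~\cite{Lin92}. Whenever a node gets colored, its neighbors remove that color from their lists. Thus, an uncolored node always has more colors in its list than it has uncolored neighbors.

\subsection{Hashing the Lists}
\begin{definition}
Let $\pi:[C]\to\{0,1\}^h$, let $L\subseteq[C]$ with $1\le|L|\le\Delta+1$, and let $s=\lfloor\log|L|\rfloor$. We say that $\pi$ \emph{spreads} $L$ if the strings in $\pi(L)$ have at least $2^s/4$ distinct prefixes of length $s$. We say that $\pi$ \emph{separates} $L$ if $|\pi(L)|\ge2^s/4$.
\end{definition}

\begin{lemma}\label{lem:hash}
For every $M$, there are functions $\pi_1,\dots,\pi_M:[C]\to\{0,1\}^h$ such that the following holds for all chains $L_1\supseteq\dots\supseteq L_M$ of non-empty lists with at most $\Delta+1$ colors.
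\begin{enumerate}
\item[(a)] $\pi_i$ spreads $L_i$ for all but at most $M/4+\log(\Delta+1)\cdot\log C+1$ indices $i$.
\item[(b)] $\pi_i$ separates $L_i$ for all but at most $M/4+\log C+1$ indices $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the functions independently and uniformly at random. Both properties hold trivially when $s\le2$. So let $3\le s\le\log(\Delta+1)$, and consider a list $R$ of size exactly $\ell=2^s$.

If $\pi_i$ does not spread $R$, all its prefixes lie in some set of $\ell/4$ prefixes. This has probability at most $2^\ell4^{-\ell}=2^{-\ell}$. If $\pi_i$ does not separate $R$, then some $3\ell/4$ elements of $R$ each collide with an earlier element. As $\ell\le2^{h/4}$ and $h\ge4$, this has probability at most $2^\ell(\ell2^{-h})^{3\ell/4}\le2^{-h\ell/4}$. Write these bounds as $2^{-\gamma\ell}$, with $\gamma=1$ in case (a) and $\gamma=h/4\ge1$ in case (b).

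Let $b_s=(\log C)/\gamma+(M+s)/\ell$. The probability that some list of size $\ell$ fails for at least $b_s$ indices is at most $C^\ell\,2^M\,2^{-\gamma\ell b_s}\le2^{-s}$. Summed over all $s\ge3$ and both cases, this is at most $1/2$. Fix functions for which none of these events occurs.

Given a chain and a value of $s$, consider the indices $i$ with $\lfloor\log|L_i|\rfloor=s$. Let $R$ consist of $2^s$ colors of the last such list. Then $R\subseteq L_i$ for all these indices, so $\pi_i$ fails for $L_i$ only if it fails for $R$. The total number of failures is therefore at most
\[
\sum_{3\le s\le\log(\Delta+1)}b_s\le\frac{\log(\Delta+1)\cdot\log C}{\gamma}+\frac M4+1.
\]
In case (b), we have $\gamma\ge\log(\Delta+1)$, which completes the proof.
\end{proof}

The functions depend only on $C$, $\Delta$, and $M$, so all nodes can find the same ones without communication.

\subsection{Coloring a Constant Fraction of the Weight}
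\begin{lemma}\label{lem:fraction}
Let $\pi:[C]\to\{0,1\}^h$ be known to all nodes. Let $U$ be a set of uncolored nodes with weights $w_v\ge0$, known to their neighbors, and with total weight $W$. One can deterministically extend the coloring to a subset of $U$ of weight at least $W/512$
\begin{enumerate}
\item[(a)] in $O(h\log^3h)$ \CONGEST rounds, if $\pi$ spreads $L_v$ for all $v\in U$;
\item[(b)] in $O(h^{3/2}\log^2h)$ \CONGEST rounds, if $\pi$ separates $L_v$ for all $v\in U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s_v=\lfloor\log|L_v|\rfloor$. Node $v$ has fewer than $2^{s_v+1}$ neighbors in $U$. For $A\subseteq U$, let $E(A)$ be the set of edges within $A$, and define
\[
\Gamma(A)=\frac14\sum_{v\in A}w_v-2\sum_{\{u,v\}\in E(A)}\big(w_u2^{-s_u}+w_v2^{-s_v}\big).
\]

\paragraph{Choosing the active nodes.} Suppose that each node of $U$ joins $A$ with probability $p=1/64$. The second sum then has expectation at most $2p^2W$. Lemma~\ref{lem:round}, applied to $-\Gamma$ with $\kappa=6$ and $\eta=1$, finds in $O(\log^*\Delta)$ rounds a set $A$ with
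\[
\Gamma(A)\ge pW/4-8p^2W=W/512.
\]
From now on, we work in $G[A]$. It suffices to color nodes of total weight at least $\Gamma(A)$.

\paragraph{Case (a).} Apply Corollary~\ref{crl:prefix} with
\[
f_v(x_v)=-w_v\cdot\1[\pi(c)\equiv_{s_v}x_v\text{ for some }c\in L_v],\qquad
f_e(x_u,x_v)=w_u\1[x_u\equiv_{s_u}x_v]+w_v\1[x_u\equiv_{s_v}x_v].
\]
We have $\E[f_v]\le-w_v/4$ and $\E[f_e]=w_u2^{-s_u}+w_v2^{-s_v}$. The computed strings therefore have total cost at most $-\Gamma(A)$. A node $v$ takes a color $c\in L_v$ with $\pi(c)\equiv_{s_v}x_v$, provided that such a color exists and that no neighbor $u\in A$ has $x_u\equiv_{s_v}x_v$. The weight of the colored nodes is at least the negative of the total cost, and hence at least $\Gamma(A)$. If two neighbors $u,v$ with $s_u\le s_v$ took the same color $c$, then $x_u\equiv_{s_u}\pi(c)\equiv_{s_u}x_v$, contrary to the rule of $u$. So the coloring is proper.

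\paragraph{Case (b).} Apply Corollary~\ref{crl:listround} with $Q_v=\pi(L_v)$ and $a_e=\min\{w_u,w_v\}$. For each edge with $x_u=x_v$, an endpoint of smaller weight gives up, with ties broken by identifiers. Every other node $v$ takes a color $c\in L_v$ with $\pi(c)=x_v$. The coloring is proper. By the inequality of arithmetic and geometric means,
\[
\frac{4a_e}{\sqrt{|Q_u||Q_v|}}\le2\Big(\frac{w_u}{|Q_u|}+\frac{w_v}{|Q_v|}\Big)\le8\big(w_u2^{-s_u}+w_v2^{-s_v}\big).
\]
Hence the colored nodes have weight at least $4\Gamma(A)\ge\Gamma(A)$.
\end{proof}

\subsection{Coloring All Nodes}
\begin{proof}[Proof of Theorem~\ref{thm:congest}]
We run $M$ iterations with the functions of Lemma~\ref{lem:hash}. An uncolored node is \emph{eligible} in iteration $i$ if $\pi_i$ spreads its current list (for part (a)) or separates it (for part (b)). The weight of $v$ is $(1+1/512)^{r_v}$, where $r_v$ counts the earlier iterations in which $v$ was eligible. To announce its weight, $v$ only sends $r_v$. In iteration $i$, we apply Lemma~\ref{lem:fraction} to $\pi_i$ and the eligible nodes.

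Since $(1-1/512)(1+1/512)<1$, the total weight of the uncolored nodes never increases. It is at most $n$ at the start, so an uncolored node always has $r_v=O(\log n)$. On the other hand, the lists of a node form a chain. By Lemma~\ref{lem:hash}, a node that is uncolored at the end has
\[
r_v\ge 3M/4-O(\log\Delta\cdot\log C)\ \text{ in part (a)},\qquad r_v\ge3M/4-O(\log C)\ \text{ in part (b)}.
\]
Thus all nodes are colored for a suitable $M=O(\log n+\log\Delta\cdot\log C)$ in part (a), and for a suitable $M=O(\log n)$ in part (b). Multiplying by the time per iteration and using $h=O(\log\Delta)$ gives the two bounds.
\end{proof}

\section{Improved Algorithm for Large Degrees and Implications}\label{sec:high}
From here on, we work in the \LOCAL model. We need the following clustering, which we construct in Section~\ref{sec:cluster}.

\begin{lemma}[Clustering]\label{lem:cluster}
Let $H$ be a graph with at most $n$ nodes, and let $1\le\beta\le\log n$. In $O(\log^2n\cdot\log^*n/\beta)$ rounds, one can deterministically assign to every node $v$ a \emph{center} $c(v)$ at distance $O(\log n/\beta)$, such that the nodes of each closed neighborhood have at most $g=\Theta(16^\beta\log n)$ distinct centers.
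\end{lemma}

\subsection{Derandomization with Few Clusters per Neighborhood}
\begin{lemma}\label{lem:derand}
Consider a class of instances on at most $n$ nodes, each described by $\poly(n)$ bits, including identifiers and inputs. There is an integer $J$ with $n\le J\le\poly(n)$ such that the following holds for $\beta$ and $g$ as in Lemma~\ref{lem:cluster}. Let $\mathcal A$ be an $r$-round randomized algorithm at the end of which each node accepts or rejects. Suppose that, on every instance, each node rejects with probability at most $J^{-g}/2$. Then one can deterministically compute an execution of $\mathcal A$ in which all nodes accept, in $O(r\log^2n\cdot\log^*n/\beta)$ rounds.
\end{lemma}
\begin{proof}
Choose $m=\poly(n)$ so that there are fewer than $2^m$ pairs consisting of an instance and one of its nodes, and let $J=nm$. Apply Lemma~\ref{lem:cluster} to $G^r$. For a node $v$, let $K_v$ be the set of centers of the nodes within distance $r$ of $v$. Then $|K_v|\le g$.

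We use a table that contains a random tape $\rho(j,u)$ for each index $j\in[J]$ and each possible identifier $u$. Every center $s$ will select an index $j_s$, and node $u$ will run $\mathcal A$ with the tape $\rho(j_{c(u)},u)$. Whether $v$ accepts depends only on the tuple $(j_s)_{s\in K_v}$. Call a tuple \emph{bad for $v$} if it makes $v$ reject. Call two tuples \emph{disjoint} if they differ in every coordinate.

\paragraph{Fixing the table.} Fill the table with independent random tapes, and fix an instance and a node $v$. The clustering does not depend on the table. Each of the at most $J^g$ tuples is bad with probability at most $J^{-g}/2$. Pairwise disjoint tuples use disjoint sets of table entries, so they are bad independently. Hence, the probability that $v$ has $m$ pairwise disjoint bad tuples is at most $(J^g\cdot J^{-g}/2)^m=2^{-m}$. By the choice of $m$, there is a table for which this happens for no instance and no node. We build such a table into the algorithm. With tapes of bounded length, it can be found by exhaustive search.

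\paragraph{Selecting the indices.} Each node $v$ learns its $r$-hop neighborhood, including the centers, and computes a maximal family of pairwise disjoint tuples that are bad for $v$. This family has fewer than $m$ members. To each center $s\in K_v$, node $v$ sends the indices that occur in coordinate $s$ of these members. A center receives fewer than $nm=J$ indices in total, and it selects an index that it did not receive.

The selected tuple of $v$ is disjoint from all members of the family of $v$. By maximality, it is not bad, so $v$ accepts. Apart from the clustering, all of this takes $O(r\log n/\beta)$ rounds.
\end{proof}

\subsection{Coloring the Nodes with Long Lists}
We apply Lemma~\ref{lem:derand} to an algorithm of Halld\'orsson, Kuhn, Nolin, and Tonoyan.

\begin{theorem}[{\cite[Corollary 1]{HKNT22}}]\label{thm:hknt}
There is a randomized $O(\log^*N)$-round \LOCAL algorithm that, with probability at least $1-1/N$, solves $(\mathit{degree}+1)$-list coloring on any $N$-node graph of minimum degree at least $\log^7N$.
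\end{theorem}

Since the nodes can draw their identifiers at random, we may assume that this algorithm ignores the given identifiers and errs with probability at most $2/N$.

\begin{theorem}\label{thm:long}
For every $1\le\beta\le\log n$, there is a threshold $d_0=O(2^{28\beta}\log^{14}n)$ such that, in any $(\mathit{degree}+1)$-list coloring instance with $C\le\poly(n)$, one can deterministically color all nodes $v$ with $|L_v|>d_0$ in $O(\log^2n\cdot(\log^*n)^2/\beta)$ rounds.
\end{theorem}
\begin{proof}
Take $J$ and $g\ge3$ from Lemma~\ref{lem:derand}, and set $N=4J^g$ and $d_0=\lceil\log^7N\rceil$. We have $\log N=O(16^\beta\log^2n)$. This gives the bound on $d_0$, as well as $\log^*N=O(\log^*n)$. Let $V'$ be the set of nodes with $|L_v|>d_0$. We may assume that $d_0<n$, as otherwise $V'$ is empty.

We pad $G[V']$ to an instance of Theorem~\ref{thm:hknt}. For each $v\in V'$, add a private clique of $|L_v|$ new nodes, and join $v$ to as many of them as needed to raise its degree to $|L_v|-1$. This gives at most $n^2+n$ nodes. Add one more clique, disconnected from the rest, to bring the number of nodes to $N$. A new node of degree $d$ gets the list $[d+1]$. All degrees are now at least $d_0$.

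Let $\mathcal A$ run the algorithm of Theorem~\ref{thm:hknt} on the padded graph. Each $v\in V'$ simulates its private clique, and the last clique need not be simulated. Afterwards, $v\in V'$ accepts if it has a color from $L_v$ that none of its neighbors in $V'$ has. Nodes outside $V'$ always accept. This takes $r=O(\log^*n)$ rounds, and each node rejects with probability at most $2/N=J^{-g}/2$. The theorem follows from Lemma~\ref{lem:derand}.
\end{proof}

\subsection{Implications on Deterministic and Randomized Coloring}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\log\Delta\le\sqrt{\log n}$, or if $n$ is below a suitable constant, apply Theorem~\ref{thm:congest}(a) with $C=\Delta+1$. In this case, $\log\Delta\cdot\log C=O(\log n)$, which gives the first bound. Otherwise, apply Theorem~\ref{thm:long} with $\beta=(\log\Delta)/56\ge1$. Then $d_0=O(\sqrt\Delta\log^{14}n)$, which is at most $\Delta$ for large $n$. All lists have $\Delta+1$ colors, so all nodes get colored, within the second bound. Both bounds are $\tO(\log^{3/2}n)$ in their ranges.
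\end{proof}

\begin{proof}[Proof of Corollary~\ref{crl:list}]
Apply Theorem~\ref{thm:long} with $\beta=\log^{2/5}n$, which takes $\tO(\log^{8/5}n)$ rounds. Each remaining node had at most $d_0$ colors, and hence fewer than $d_0=2^{O(\beta)}$ neighbors. Theorem~\ref{thm:congest}(b) colors these nodes in $\tO(\beta^{3/2})\cdot\log n=\tO(\log^{8/5}n)$ rounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{crl:rand}]
For $\Delta\ge\log^3n$, a $(\Delta+1)$-coloring can be computed with high probability in $O(\log^*n)$ rounds~\cite[Corollary 2]{HKNT22}. So let $\Delta<\log^3n$. The algorithm of~\cite{CLP20}, with the shattering analysis of~\cite{GHMN26}, succeeds with high probability in $O(\log^*n+T)$ rounds. Here, $T$ is the deterministic complexity of the $(\mathit{degree}+1)$-list coloring instances that it leaves behind, whose components have at most $n'=\poly(\log n)$ nodes. We may take $n'\ge\log^4n$. Then the color space $[\Delta+1]$ has size at most $n'$, and the identifiers have $O(n')$ bits. Corollary~\ref{crl:list} gives $T=\tO(\log^{8/5}n')=\tO(\log^{8/5}\log n)$.
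\end{proof}

\section{The Clustering Algorithm}\label{sec:cluster}
It remains to prove Lemma~\ref{lem:cluster}. Every node is a potential center and has a weight, whose influence decays exponentially with the distance. A node settles as soon as a single center accounts for a constant fraction of the squared influence on it. Until then, multiplying each weight by $1$ or $3$ at random makes the influences more concentrated. Pairwise terms suffice to analyze this, so Lemma~\ref{lem:round} applies.

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
Let $\gamma=10^{-6}$, $P=\lceil14\log n\rceil$, and $R=\lceil(2P+\log n)/\beta\rceil=O(\log n/\beta)$. Each node $s$ has a weight $y_s$, initially $1$. Define
\[
b_{v,s}=y_s\,2^{-\beta\dist(v,s)},\qquad S_v=\sum_{s}b_{v,s},\qquad Z_v=\sum_{s}b_{v,s}^2,\qquad\Psi_v=\frac{S_v^2}{Z_v},
\]
where the sums range over the nodes $s$ within distance $R$ of $v$. Note that $1\le\Psi_v\le n$. Initially, all nodes are unsettled. There are $P$ phases, each with two steps.
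\begin{enumerate}
\item If an unsettled node $v$ has a node $s$ within distance $R$ with $b_{v,s}^2\ge\gamma^2Z_v$, it sets $c(v)=s$ for one such $s$ and becomes settled for good.
\item Every node $s$, settled or not, chooses a sign $\sigma_s\in\{-1,1\}$ as described below, and it multiplies $y_s$ by $2+\sigma_s$.
\end{enumerate}

\paragraph{Choosing the signs.} Let $U$ be the set of nodes that are unsettled after the first step of a phase. For $v\in U$ and $s$ within distance $R$ of $v$, let $p_{v,s}=b_{v,s}/S_v$ and $p'_{v,s}=b_{v,s}^2/Z_v$. For other $s$, set both to $0$. These are two probability distributions on $s$. All their entries are at most $\gamma$, because $v$ did not settle and $\sqrt{Z_v}\le S_v$. Define
\[
A_v=\sum_sp_{v,s}\,\sigma_s,\qquad B_v=\sum_sp'_{v,s}\,\sigma_s,
\]
both of which lie in $[-1,1]$. Since $(2+\sigma_s)^2=5+4\sigma_s$, the second step multiplies $\Psi_v$ by
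\begin{equation}\label{eq:ratio}
\frac{(2+A_v)^2}{5+4B_v}\ \le\ 0.85+8100\,(A_v^2+B_v^2).
\end{equation}
To see the inequality, note that the left side is at most $3721/4380<0.85$ if $|A_v|,|B_v|\le1/30$, and that it is always at most $9$.

Let $\Psi=\sum_{v\in U}\Psi_v$. Expanding the squares gives
\[
\sum_{v\in U}\Psi_v(A_v^2+B_v^2)\le2\gamma\Psi+\sum_{\{s,s'\}}f_{s,s'},\qquad
f_{s,s'}=2\sigma_s\sigma_{s'}\sum_{v\in U}\Psi_v\big(p_{v,s}p_{v,s'}+p'_{v,s}p'_{v,s'}\big),
\]
where the sum is over pairs of distinct nodes. The terms $f_{s,s'}$ are edge terms on $H^{2R}$, and both endpoints can compute them in $O(R)$ rounds. They have mean zero, and $\sum|f_{s,s'}|\le2\Psi$. We apply Lemma~\ref{lem:round} to $H^{2R}$ with $\kappa=1$ and $\eta=\gamma$, using the identifiers as the proper coloring. In $O(R\log^*n)$ rounds of $H$, this gives signs with $\sum_{v\in U}\Psi_v(A_v^2+B_v^2)\le4\gamma\Psi$. By \eqref{eq:ratio}, the new value of $\sum_{v\in U}\Psi_v$ is at most $(0.85+32400\gamma)\Psi\le0.9\Psi$.

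\paragraph{All nodes settle.} The sum of $\Psi_v$ over the unsettled nodes starts at no more than $n^2$, and each phase multiplies it by at most $0.9$. After $P$ phases, it is less than $1$. Since $\Psi_v\ge1$, no unsettled node is left. The total number of rounds is $O(PR\log^*n)$, as claimed.

\paragraph{Each neighborhood has few centers.} Consider the first step of some phase. Let $\hat Z_v$ be the sum of $b_{v,s}^2$ over \emph{all} nodes $s$ in the component of $v$. We always have $1\le y_s\le3^P$. Hence $Z_v\ge1$, and $b_{v,s}\le1/n$ whenever $\dist(v,s)>R$. It follows that $\hat Z_v\le Z_v+1\le2Z_v$.

Let $u$ be a node in the closed neighborhood of $v$ that settles in this step, and let $s=c(u)$. The influences of any node on $u$ and on $v$ differ by a factor of at most $2^\beta$. Therefore,
\[
b_{v,s}^2\ \ge\ 4^{-\beta}\,b_{u,s}^2\ \ge\ 4^{-\beta}\gamma^2\,\hat Z_u/2\ \ge\ 16^{-\beta}\gamma^2\,\hat Z_v/2 .
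\]
At most $2\cdot16^\beta/\gamma^2$ nodes $s$ can satisfy this inequality. Over all $P$ phases, the closed neighborhood of $v$ thus acquires $O(16^\beta\log n)$ distinct centers.
\end{proof}

\end{document}
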